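\documentclass{amsart}
\usepackage{amssymb, amsmath, mathrsfs, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\nbd}{\nobreakdash}
\newcommand{\homeo}{\cong}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cardc}{\mathfrak{c}}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\ints}{\mathbb{Z}}
\newcommand{\msK}{\mathscr{K}}
\newcommand{\msP}{\mathscr{P}}
\newcommand{\msS}{\mathscr{S}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfT}{\mathbf{T}}
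\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Pointed factors, absorption, and large homogeneous compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that every zero\nbd-dimensional compactum is a factor of a zero\nbd-dimensional homogeneous compactum. Hence, every compactum is a continuous image of a homogeneous compactum, and van Douwen's Problem has a positive solution. We also construct path\nbd-connected homogeneous compacta of small inductive dimension $1$ whose cellularity is any prescribed uncountable limit cardinal, or any prescribed cardinal in $[\lambda,2^\lambda]$ for a singular $\lambda$.
\end{abstract}

\maketitle

\section{Introduction}

Maurice \cite{Maurice} found zero\nbd-dimensional homogeneous compacta of cellularity $\cardc$. Milovich \cite{amalgams} amalgamated copies of one of them over a circle and obtained a path\nbd-connected homogeneous compactum with cellularity $\cardc$, weight $\cardc$, and small inductive dimension $1$. His space is \emph{exceptional}, meaning that it is not homeomorphic to a product of dyadic compacta and first countable compacta; van Mill \cite{vanMill} had earlier given a consistent example of an exceptional homogeneous compactum. Nevertheless, as observed in \cite{noetherian}, the known homogeneous compacta were all continuous images of products of compacta of weight at most $\cardc$, and so had cellularity at most $\cardc$. Van Douwen's Problem asks whether a homogeneous compactum can have larger cellularity. A more general question is whether every compactum is a continuous image of a homogeneous compactum. For the history of these problems, see \cite{survey,Kunen,opit2}. To our knowledge, no consistent answer to either was known, and \cite{pin} lists the second as open even for $\omega_1+1$, $\beta\omega$, and $\beta\omega\setminus\omega$.

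Several partial results concern products. Uspenski\u\i\ \cite{Uspenskii} showed that every nonempty space has a homogeneous product with some other space, but that space need not be compact. Motorov \cite{Motorov89} proved that $K^\omega$ is homogeneous for every first countable zero\nbd-dimensional compactum $K$; Dow and Pearl \cite{DowPearl} removed the assumption of compactness. Milovich \cite{pin} proved that $K\times 2^{\chi(K)}$ has a weaker property, pin homogeneity, for every compactum $K$. In the negative direction, Kunen \cite{Kunen} showed that the product of an infinite compact $F$\nbd-space with compacta of character less than $\cardc$ is never homogeneous.

We answer both questions positively. A \emph{compactum} is a nonempty compact Hausdorff space, and a \emph{Boolean space} is a zero\nbd-dimensional compactum.

\begin{theorem}\label{THMabsorb}
For every uncountable limit cardinal $\lambda$, there is a homogeneous Boolean space $X_\lambda$ such that $K\times X_\lambda\homeo X_\lambda$ for all Boolean spaces $K$ of weight less than $\lambda$. Moreover, $X_\lambda$ has cellularity $\lambda$, density $\lambda$, and weight $2^{<\lambda}$.
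\end{theorem}

\begin{corollary}\label{CORimage}
Every Boolean space is a retract of a homogeneous Boolean space. Every compactum is a continuous image of a homogeneous Boolean space.
\end{corollary}

Zero\nbd-dimensionality cannot be dropped from the first assertion, for Motorov \cite{Motorov85} showed that some metrizable continuum is not a retract of any homogeneous compactum; see also \cite{coset}.

The main theorem of \cite{amalgams} can now be carried to arbitrarily large cardinals, with exact control of the cellularity.

\begin{theorem}\label{THMpath}
Suppose that $\nu$ is an uncountable limit cardinal, or that $\lambda\leq\nu\leq 2^\lambda$ for some singular cardinal $\lambda$. Then there is a path\nbd-connected homogeneous compactum $Y$ with cellularity $\nu$, density $\nu$, and small inductive dimension $1$. If $\nu$ is a strong limit, or $\nu=2^\lambda$ with $\lambda$ singular, then $Y$ can be taken to have weight $\nu$.

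Moreover, if $\kappa$ is infinite and $2^\kappa<\nu$, then $Y$ is not a continuous image of a product of compacta each of which has character at most $\kappa$ or has $(2^\kappa)^+$ as a caliber. In particular, if $\nu>\cardc$, then $Y$ is not even a continuous image of a product of dyadic compacta and first countable compacta.
\end{theorem}

The main new step is Theorem~\ref{THMdivide}: given a point $k$ of a Boolean space $K$, we build a Boolean space in which \emph{every} point has $\la K,k\ra$ as a direct factor. Homogeneity then follows by the decomposition method of Pe\l czy\'nski \cite{Pelczynski}, also known as the Eilenberg swindle.

\section{Pointed factors}

Our terminology and the standard facts we use about cardinal functions come from \cite{engelking,juhasz}. Cardinal functions take only infinite values.

\begin{definition}
A \emph{pointed space} is a pair $\la K,k\ra$ where $K$ is a space and $k\in K$. We write $\la K,k\ra\homeo\la H,h\ra$ if some homeomorphism from $K$ to $H$ sends $k$ to $h$. Products of pointed spaces are formed coordinatewise. A pointed space $\bfA$ \emph{divides} a pointed space $\bfB$ if $\bfB\homeo\bfA\times\bfC$ for some pointed space $\bfC$.
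\end{definition}

Thus, $X$ is homogeneous iff $\la X,x\ra\homeo\la X,y\ra$ for all $x,y\in X$. Observe that if $\bfA_\xi$ divides $\bfB_\xi$ for all $\xi$, then $\prod_\xi\bfA_\xi$ divides $\prod_\xi\bfB_\xi$.

We begin with a pigeonhole principle: a suitable system of clopen constraints, each involving two coordinates, forces some coordinate to equal $k$. We use the theorem of Todor\v cevi\'c \cite{Todorcevic} that, for every regular infinite $\kappa$, there is a map from $[\kappa^+]^2$ to $\kappa$ that takes every value on $[E]^2$ whenever $E\subseteq\kappa^+$ and $\card{E}=\kappa^+$. Remark~\ref{REMelementary} gives an elementary substitute.

\begin{lemma}\label{LEMpigeon}
Let $K$ be a Boolean space of weight at most $\kappa$, where $\kappa$ is regular, and let $k\in K$. Then there are a set $I$ of size $\kappa^+$ and clopen neighborhoods $U_{ij}=U_{ji}$ of $k$, for distinct $i,j\in I$, with the following property. If $\la m_i\ra_{i\in I}\in K^I$ and
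\begin{equation}\label{EQconstraint}
m_i\in U_{ij}\text{ or }m_j\in U_{ij}\quad\text{for all distinct }i,j\in I,
\end{equation}
then $m_i=k$ for some $i\in I$.
\end{lemma}
\begin{proof}
Let $\la V_\alpha\ra_{\alpha<\kappa}$ list a clopen local base at $k$, possibly with repetitions. Set $I=\kappa^+$, let $\gamma\colon[I]^2\rightarrow\kappa$ be a map given by Todor\v cevi\'c's theorem, and set $U_{ij}=V_{\gamma\{i,j\}}$. Suppose $m_i\not=k$ for all $i\in I$. Then, for some $\alpha<\kappa$, the set $E=\{i\in I: m_i\not\in V_\alpha\}$ has size $\kappa^+$. Any distinct $i,j\in E$ with $\gamma\{i,j\}=\alpha$ violate \eqref{EQconstraint}.
\end{proof}

\begin{remark}\label{REMelementary}
If we allow $\card{I}=2^\kappa$, then no partition theorem is needed. Let $I$ be the disjoint union of $\kappa$ and the set of all $\psi\colon\kappa\rightarrow\kappa$. Set $U_{\alpha\psi}=U_{\psi\alpha}=V_\alpha\cap V_{\psi(\alpha)}$, and set $U_{ij}=K$ for all other pairs. If \eqref{EQconstraint} holds and $m_\alpha\not=k$ for all $\alpha<\kappa$, then choose $\psi$ such that $m_\alpha\not\in V_{\psi(\alpha)}$ for all $\alpha<\kappa$. Then $m_\psi\in\bigcap_{\alpha<\kappa}V_\alpha=\{k\}$. This version suffices for Theorem~\ref{THMabsorb} at strong limit cardinals, and hence for Corollary~\ref{CORimage}.
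\end{remark}

The subspace of $K^I$ defined by \eqref{EQconstraint} need not split as a product along its coordinates. To obtain a space that does, we give each $i\in I$ an array of points of $K$, one entry of which is on display. Whenever the displayed entry of the $i$th array is moved out of $U_{ij}$, we translate the $j$th array by one step in a direction reserved for $i$; whenever it is moved into $U_{ij}$, we translate by one step in the opposite direction. It turns out that the displayed entries always obey \eqref{EQconstraint}.

\begin{theorem}\label{THMdivide}
Let $K$ be a Boolean space of weight at most $\kappa$, where $\kappa$ is regular, and let $k\in K$. Then there is a Boolean space $H$ of weight at most $\kappa^+$ such that $\la K,k\ra$ divides $\la H,h\ra$ for all $h\in H$.
\end{theorem}
\begin{proof}
Let $I$ and the sets $U_{ij}$ be as in Lemma~\ref{LEMpigeon}. Let $\varepsilon_{ij}\colon K\rightarrow\{0,1\}$ be the characteristic function of $K\setminus U_{ij}$. Let $G$ be the additive group of finitely supported functions from $I$ to $\ints$, with standard basis $\la e_i\ra_{i\in I}$. Set $\Omega=K^{I\times G}$, which is a Boolean space of weight at most $\kappa^+$.

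For each $i\in I$, define $\sigma_i\colon\Omega\times K\rightarrow\Omega$ by letting $y=\sigma_i(x,m)$ be given by
\begin{align*}
y(i,0)&=m,\\
y(i,g)&=x(i,g)&&\text{if }g\not=0,\\
y(j,g)&=x(j,\,g-d_je_i)&&\text{if }j\not=i,
\end{align*}
where $d_j=\varepsilon_{ij}(m)-\varepsilon_{ij}(x(i,0))\in\{-1,0,1\}$. Each $d_j$ is a locally constant function of $\la x,m\ra$. Hence, each coordinate of $\sigma_i$ agrees locally with a coordinate projection of $\Omega\times K$, so $\sigma_i$ is continuous. For all $x\in\Omega$ and $m,m'\in K$, we have
\begin{equation}\label{EQlaws}
\begin{gathered}
\sigma_i(x,m)(i,0)=m,\qquad\sigma_i(x,x(i,0))=x,\\
\sigma_i(\sigma_i(x,m),m')=\sigma_i(x,m').
\end{gathered}
\end{equation}
The first two identities are immediate. The third holds because the two translations of the $j$th array add up to $\bigl(\varepsilon_{ij}(m')-\varepsilon_{ij}(x(i,0))\bigr)e_i$.

Let $D$ be the smallest subset of $\Omega$ that contains the constant function with value $k$ and is closed under $x\mapsto\sigma_i(x,m)$ for all $i\in I$ and $m\in K$. Let $H$ be the closure of $D$. By continuity, each $\sigma_i$ maps $H\times K$ into $H$. Set $F_i=\{x\in H: x(i,0)=k\}$. By \eqref{EQlaws}, the continuous maps
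\begin{align*}
H&\rightarrow K\times F_i,&x&\mapsto\la x(i,0),\,\sigma_i(x,k)\ra,\\
K\times F_i&\rightarrow H,&\la m,z\ra&\mapsto\sigma_i(z,m)
\end{align*}
are inverse to each other. Therefore, $\la H,h\ra\homeo\la K,k\ra\times\la F_i,h\ra$ for all $h\in F_i$, and it suffices to show that $H=\bigcup_{i\in I}F_i$. By Lemma~\ref{LEMpigeon}, this follows if, for all distinct $i,j\in I$, every $x\in H$ satisfies
\begin{equation}\label{EQdisplay}
x(i,0)\in U_{ij}\quad\text{or}\quad x(j,0)\in U_{ij}.
\end{equation}
Since \eqref{EQdisplay} defines a closed subset of $\Omega$, we need only verify it for $x\in D$.

Fix distinct $i,j\in I$. For $x\in D$, set
\begin{equation*}
A_x=\{g\in G: x(i,g)\not\in U_{ij}\}\quad\text{and}\quad B_x=\{g\in G: x(j,g)\not\in U_{ij}\}.
\end{equation*}
These sets are finite because $x$ differs from $k$ at only finitely many coordinates. Hence, we may define Laurent polynomials
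\begin{equation*}
a_x=\sum_{g\in A_x}t^{g(j)}\quad\text{and}\quad b_x=\sum_{g\in B_x}t^{g(i)}
\end{equation*}
in $\ints[t,t^{-1}]$. Consider the injective operations
\begin{equation*}
P_i\la a,b\ra=\la a+1,\,tb\ra\quad\text{and}\quad P_j\la a,b\ra=\la ta,\,b+1\ra
\end{equation*}
on pairs of Laurent polynomials. Let $\msP$ be the set of pairs obtained from $\la 0,0\ra$ by finitely many applications of $P_i$ and $P_j$. No negative power of $t$ occurs in a member of $\msP$. Therefore, the first entry of a pair in $P_j[\msP]$ has constant term $0$, as does the second entry of a pair in $P_i[\msP]$. Since $\msP=\{\la 0,0\ra\}\cup P_i[\msP]\cup P_j[\msP]$, the following hold for all $\la a,b\ra\in\msP$.
\begin{enumerate}
\item\label{popi} If $a$ has nonzero constant term, then $\la a,b\ra\in P_i[\msP]$.
\item\label{popj} If $b$ has nonzero constant term, then $\la a,b\ra\in P_j[\msP]$.
\item\label{notboth} At least one of $a$ and $b$ has constant term $0$.
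\end{enumerate}

We claim that $\la a_x,b_x\ra\in\msP$ for all $x\in D$. The constant function with value $k$ yields $\la 0,0\ra$. Suppose the claim holds for $x\in D$, and let $y=\sigma_l(x,m)$. If $l\not\in\{i,j\}$, then $A_y$ and $B_y$ are translates of $A_x$ and $B_x$ by multiples of $e_l$. Such translations change neither $g(i)$ nor $g(j)$, so $\la a_y,b_y\ra=\la a_x,b_x\ra$. Next, suppose $l=i$, and set $d=\varepsilon_{ij}(m)-\varepsilon_{ij}(x(i,0))$. Then $B_y=B_x+de_i$, and there are three cases.
\begin{itemize}
\item If $d=0$, then $A_y=A_x$, so $\la a_y,b_y\ra=\la a_x,b_x\ra$.
\item If $d=1$, then $0\not\in A_x$ and $A_y=A_x\cup\{0\}$, so $\la a_y,b_y\ra=P_i\la a_x,b_x\ra\in\msP$.
\item If $d=-1$, then $0\in A_x$ and $A_y=A_x\setminus\{0\}$, so $P_i\la a_y,b_y\ra=\la a_x,b_x\ra$. Because $0\in A_x$, the constant term of $a_x$ is positive; whence, $\la a_x,b_x\ra\in P_i[\msP]$ by (\ref{popi}). Since $P_i$ is injective, $\la a_y,b_y\ra\in\msP$.
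\end{itemize}
As $U_{ji}=U_{ij}$, the case $l=j$ is symmetric, with (\ref{popj}) in place of (\ref{popi}). This proves the claim.

Finally, if $x\in D$ violated \eqref{EQdisplay}, then $0\in A_x\cap B_x$, so $a_x$ and $b_x$ would both have positive constant term, contrary to (\ref{notboth}).
\end{proof}

The use of identities like \eqref{EQlaws} to describe a product decomposition is familiar in computer science, where they are the laws of a very well behaved lens \cite{lenses}.

\section{Absorbing products}

We now prove Theorem~\ref{THMabsorb} and then extend the range of cellularities that it provides. Upper bounds will come from the Hewitt--Marczewski--Pondiczery theorem: a product of at most $2^\nu$ spaces of density at most $\nu$ has density at most $\nu$.

\begin{proof}[Proof of Theorem~\ref{THMabsorb}]
Set $\theta=2^{<\lambda}$, so that $\lambda\leq\theta\leq 2^\lambda$. Let $\msK$ contain exactly one copy of each Boolean space of weight less than $\lambda$. A Boolean space of weight $\mu$ is homeomorphic to a closed subset of the Cantor cube $2^\mu$, which has $2^\mu$ points and $2^\mu$ closed subsets. Hence, $\msK$ and all its members have size at most $\theta$. Set
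\begin{equation*}
X_\lambda=\prod_{K\in\msK}K^\theta\quad\text{and}\quad\bfT=\prod_{K\in\msK}\,\prod_{k\in K}\la K,k\ra^\theta.
\end{equation*}
Clearly, $K\times X_\lambda\homeo X_\lambda$ for all $K\in\msK$. Likewise, $\bfA\times\bfT\homeo\bfT$ whenever $\bfA$ is a product of at most $\theta$ pointed Boolean spaces of weight less than $\lambda$. In particular, for all $x\in X_\lambda$, we have
\begin{equation}\label{EQabsorb}
\bfT\times\bfT\homeo\bfT\quad\text{and}\quad\la X_\lambda,x\ra\times\bfT\homeo\bfT.
\end{equation}

Fix $x\in X_\lambda$; we show that $\bfT$ divides $\la X_\lambda,x\ra$. Write $\bfT$ as $\prod_{\xi<\theta}\la K_\xi,k_\xi\ra$ where $K_\xi\in\msK$. Since $\lambda$ is a limit cardinal, $w(K_\xi)^{++}<\lambda$. Hence, Theorem~\ref{THMdivide}, applied with $\kappa=w(K_\xi)^+$, gives $H_\xi\in\msK$ such that $\la K_\xi,k_\xi\ra$ divides $\la H_\xi,h\ra$ for all $h\in H_\xi$. Every member of $\msK$ occurs $\theta$ times in the product defining $X_\lambda$, so we may injectively assign to each $\xi<\theta$ a coordinate of that product at which the factor is $H_\xi$. If $h_\xi$ is the value of $x$ at that coordinate, then $\bfT$ divides $\prod_{\xi<\theta}\la H_\xi,h_\xi\ra$, which divides $\la X_\lambda,x\ra$.

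Choose $\bfC$ such that $\la X_\lambda,x\ra\homeo\bfC\times\bfT$. By \eqref{EQabsorb},
\begin{equation*}
\la X_\lambda,x\ra\homeo\bfC\times\bfT\homeo\bfC\times\bfT\times\bfT\homeo\la X_\lambda,x\ra\times\bfT\homeo\bfT.
\end{equation*}
Since $\bfT$ does not depend on $x$, the space $X_\lambda$ is homogeneous.

For each infinite $\mu<\lambda$, the one\nbd-point compactification of a discrete space of size $\mu$ is a factor of $X_\lambda$; hence, $c(X_\lambda)\geq\lambda$. On the other hand, $X_\lambda$ is a product of $\theta\leq 2^\lambda$ spaces of weight less than $\lambda$, so $d(X_\lambda)\leq\lambda$ and $w(X_\lambda)\leq\theta$. Since $X_\lambda$ contains the Cantor cube of weight $\theta$, its weight is exactly $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CORimage}]
A Boolean space $K$ is a retract of $K\times X_\lambda$, which is homogeneous for all limit cardinals $\lambda>w(K)$. Every compactum is a continuous image of a Boolean space.
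\end{proof}

To reach cardinals between $\lambda$ and $2^\lambda$, we use spaces that may have large weight, but whose weight drops below $\lambda$ when suitable clopen sets are collapsed.

\begin{definition}
A point $p$ of a Boolean space $P$ is \emph{$\lambda$\nbd-small} if there is a continuous map $f$ from $P$ into a Boolean space of weight less than $\lambda$ such that every fiber of $f$ with more than one point is open and omits $p$.
\end{definition}

By restricting $f$, we see that $p$ remains $\lambda$\nbd-small in every clopen subspace containing it. The next lemma adapts the device of absorbing clopen sets into distinct coordinates of a power, which goes back to the first countable case \cite{DowPearl,Motorov89}.

\begin{lemma}\label{LEMcollapse}
Let $p$ be a $\lambda$\nbd-small point of a Boolean space $P$, and let $\mu\geq\lambda$. Suppose $W$ is a Boolean space such that $Q\times W\homeo W$ for all nonempty clopen $Q\subseteq P$. Then there is a pointed Boolean space $\bfL$ of weight less than $\lambda$ such that
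\begin{equation*}
\la P,p\ra\times\la W^\mu,y\ra\homeo\bfL\times\la W^\mu,y\ra\quad\text{for all }y\in W^\mu.
\end{equation*}
\end{lemma}
\begin{proof}
Let $f$ witness that $p$ is $\lambda$\nbd-small, let $L$ be its range, and set $\bfL=\la L,f(p)\ra$. Let $J$ be the set of points of $L$ whose fiber has more than one point. Since $f\colon P\rightarrow L$ is a quotient map, every point of $J$ is isolated in $L$. Hence, $\card{J}<\lambda$, and there is an injection $l\mapsto\xi_l$ from $J$ to $\mu$. For each $l\in J$, choose a homeomorphism $h_l\colon f^{-1}\{l\}\times W\rightarrow W$.

Define $\Phi\colon P\times W^\mu\rightarrow L\times W^\mu$ by $\Phi(q,z)=\la f(q),z'\ra$, where $z'$ is as follows. If $f(q)\not\in J$, then $z'=z$. If $f(q)=l\in J$, then $z'(\xi_l)=h_l(q,z(\xi_l))$ and $z'$ agrees with $z$ elsewhere. For each $l\in L$, the map $\Phi$ is a bijection from $f^{-1}\{l\}\times W^\mu$ to $\{l\}\times W^\mu$; hence, $\Phi$ is a bijection. For $l\in J$, the coordinate $z'(\xi_l)$ equals $h_l(q,z(\xi_l))$ on the clopen set $f^{-1}\{l\}\times W^\mu$ and equals $z(\xi_l)$ off that set. All other coordinates of $z'$ are those of $z$. Thus, $\Phi$ is continuous and, by compactness, a homeomorphism. Since $f(p)\not\in J$, we have $\Phi(p,y)=\la f(p),y\ra$.
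\end{proof}

\begin{lemma}\label{LEMtree}
Suppose $\lambda$ is singular and $\lambda\leq\nu\leq 2^\lambda$. Then there is a Boolean space $K$ with $w(K)=c(K)=\nu$ in which every point is $\lambda$\nbd-small.
\end{lemma}
\begin{proof}
Let $D$ be a set of $\nu$ functions from $\lambda$ to $2$. Set $R=\{s\restrict\alpha: s\in D\text{ and }\alpha\leq\lambda\}$, a tree of size $\nu$. Let $K$ be the set of all downward closed chains in $R$, including the empty one. Identifying sets with characteristic functions makes $K$ a closed subspace of $2^R$, so $w(K)\leq\nu$. For $u\in R$, the set $C_u=\{q\in K: u\in q\}$ is clopen. For $s\in D$, the sets $C_s$ are distinct singletons. Hence, $w(K)=c(K)=\nu$.

Let $p\in K$, and let $\delta\leq\lambda+1$ be the order type of $p$. We shall find $S\subseteq R$ of size less than $\lambda$ such that the map $f\colon K\rightarrow 2^S$ given by $f(q)=q\cap S$ witnesses that $p$ is $\lambda$\nbd-small.

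First, suppose $\delta=\lambda+1$. Let $S$ consist of the last element of $p$. Then the fibers of $f$ are $\{p\}$ and its complement, both of which are open.

Second, suppose $\delta<\lambda$. Let $M$ be the set of minimal elements of $R\setminus p$, and set $S=p\cup M$. Every element of $M$ is a one\nbd-term extension of an element of $p$ or the union of an initial segment of $p$; hence, $\card{S}<\lambda$. If $q\subseteq p$, then $f(q)=q$. Otherwise, the least element $u$ of $q\setminus p$ is in $M$, and $f(q)=\{v\in R: v\subseteq u\}$. Thus, the fibers of $f$ are the singletons $\{q\}$ for $q\subseteq p$ and the sets $C_u$ for $u\in M$. The latter are open and omit $p$.

Third, suppose $\delta=\lambda$, and set $s=\bigcup p$. Let $\la\alpha_\xi\ra_{\xi\leq\cf\lambda}$ be a continuous strictly increasing sequence of ordinals with last term $\lambda$. Set $S=R\cap\{s\restrict\alpha_\xi:\xi\leq\cf\lambda\}$, which has size $\cf\lambda<\lambda$. For $q\in K$, the set $f(q)$ is an initial segment of the well\nbd-ordered set $S$; let $\eta$ be its order type. If $\eta$ is zero or a successor, then the fiber through $q$ is open, for it consists of the chains that contain the last element of $f(q)$, if there is one, and omit the first element of $S\setminus f(q)$, if there is one. If $\eta$ is a limit ordinal, then $q$ contains $s\restrict\alpha$ for all $\alpha<\alpha_\eta$ and omits $s\restrict\alpha_\eta$. Any element of $q$ of length at least $\alpha_\eta$ would extend $s\restrict\alpha_\eta$, so there is none. Hence, $q=\{s\restrict\alpha:\alpha<\alpha_\eta\}$, and the fiber through $q$ is a singleton. This applies to $q=p$, for which $\eta=\cf\lambda$.
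\end{proof}

\begin{theorem}\label{THMinterval}
Suppose $\lambda$ is singular and $\lambda\leq\nu\leq 2^\lambda$. Then there is a homogeneous Boolean space $Z$ with cellularity $\nu$, density $\nu$, and weight $\nu\cdot 2^{<\lambda}$.
\end{theorem}
\begin{proof}
Let $K$ be as in Lemma~\ref{LEMtree}, and let $X_\lambda$ and $\bfT$ be as in the proof of Theorem~\ref{THMabsorb}. Let $W$ be the product of the spaces $Q^\omega$, where $Q$ ranges over the $\nu$ nonempty clopen subsets of $K$. Then $Q\times W\homeo W$ for all such $Q$. Set $\mu=\nu\cdot 2^{<\lambda}$ and $V=W^\mu$ and $Z=V\times X_\lambda^\mu$.

Let $x,y\in V$. Regrouping coordinates, we may write
\begin{equation*}
\la V,x\ra\homeo\prod_{\xi<\mu}\la Q_\xi,p_\xi\ra\quad\text{and}\quad\la V,y\ra\homeo\prod_{\xi<\mu}\la W^\mu,y_\xi\ra,
\end{equation*}
where each $Q_\xi$ is clopen in $K$. Applying Lemma~\ref{LEMcollapse} for each $\xi$, we obtain pointed Boolean spaces $\bfL_\xi$ of weight less than $\lambda$ such that
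\begin{equation*}
\la V,x\ra\times\la V,y\ra\homeo\la V,y\ra\times\prod_{\xi<\mu}\bfL_\xi.
\end{equation*}
Since $\bfL_\xi\times\bfT\homeo\bfT$ for all $\xi$, it follows that
\begin{equation*}
\la V,x\ra\times\la V,y\ra\times\bfT^\mu\homeo\la V,y\ra\times\bfT^\mu.
\end{equation*}
The left side is symmetric in $x$ and $y$; hence, $\la V,x\ra\times\bfT^\mu\homeo\la V,y\ra\times\bfT^\mu$. Since $\la X_\lambda^\mu,z\ra\homeo\bfT^\mu$ for all $z\in X_\lambda^\mu$, the space $Z$ is homogeneous.

As $K$ is a factor of $Z$, we have $c(Z)\geq\nu$. Also, $Z$ is a product of $\mu\leq 2^\nu$ spaces of weight at most $\nu$, and $\mu$ of these have more than one point. Hence, $d(Z)\leq\nu$ and $w(Z)=\mu$.
\end{proof}

\section{Large path\nbd-connected homogeneous compacta}

The passage to path\nbd-connected spaces is due to Milovich, who pointed out in \cite[Remark~4.6]{amalgams} that it would apply to any solution of van Douwen's Problem. We recall the special case of his construction that we need.

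\begin{definition}
Let $C$ be the unit circle and $\msS$ the set of its open semicircles. For $p\in C$, set $\msS_p=\{S\in\msS: p\in S\}$. Given a space $Z$, let $\mathrm{Am}(Z)$ be the set of pairs $\la p,y\ra$ with $p\in C$ and $y\in Z^{\msS_p}$. Give $\mathrm{Am}(Z)$ the topology generated by the sets
\begin{equation*}
[S,U]=\{\la p,y\ra: p\in S\text{ and }y(S)\in U\}
\end{equation*}
for $S\in\msS$ and $U$ open in $Z$.
\end{definition}

This is the amalgam with base space $C$, subbase $\msS$, and all factors equal to $Z$. The map $\la p,y\ra\mapsto\la p,y\restrict\msS_p\ra$ is a continuous surjection from $C\times Z^{\msS}$ to $\mathrm{Am}(Z)$, and the fiber of $\mathrm{Am}(Z)$ over $p\in C$ is homeomorphic to $Z^{\msS_p}$. Since no semicircle in $\msS$ contains two antipodal points, and the rotations preserve $\msS$ and act transitively on $C$, Theorems~2.2 and~3.1 and Lemmas~4.3 and~4.4 of \cite{amalgams} yield the following.

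\begin{lemma}[Milovich]\label{LEMamalgam}
If $Z$ is a homogeneous Boolean space, then $\mathrm{Am}(Z)$ is a path\nbd-connected homogeneous compactum and $\ind\mathrm{Am}(Z)=1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{THMpath}]
By Theorem~\ref{THMabsorb} or Theorem~\ref{THMinterval}, there is a homogeneous Boolean space $Z$ with $c(Z)=d(Z)=\nu$. Set $Y=\mathrm{Am}(Z)$. By Lemma~\ref{LEMamalgam}, $Y$ is a path\nbd-connected homogeneous compactum with $\ind Y=1$. Fix $S\in\msS$. The map $U\mapsto[S,U]$ sends disjoint nonempty open sets to disjoint nonempty open sets, so $c(Y)\geq\nu$. Since $\card{\msS}=\cardc\leq 2^\nu$, we have $d(Y)\leq d(C\times Z^{\msS})\leq\nu$. Thus, $c(Y)=d(Y)=\nu$.

The compactum $Y$ contains a copy of $Z^{\cardc}$ and is a continuous image of $C\times Z^{\cardc}$; hence, $w(Y)=w(Z)\cdot\cardc$. If $\nu$ is a strong limit, then take $Z=X_\nu$. If $\nu=2^\lambda$ with $\lambda$ singular, then take $Z$ from Theorem~\ref{THMinterval}. In both cases, $w(Z)=\nu\geq\cardc$, so $w(Y)=\nu$.

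Finally, suppose $2^\kappa<\nu$, and set $\rho=(2^\kappa)^+$. By Arhangel$'$ski\u\i's theorem, a compactum of character at most $\kappa$ has at most $2^\kappa$ points, so it has $\rho$ as a caliber. By \v Sanin's theorem, a regular uncountable cardinal that is a caliber of every factor of a product is a caliber of the product. Calibers also pass to continuous images. Therefore, if $Y$ were an image of a product of the kind described, then $\rho$ would be a caliber of $Y$, contradicting $c(Y)=\nu\geq\rho$. The last assertion of the theorem is the case $\kappa=\omega$, for $\cardc^+$ is a caliber of every dyadic compactum.
\end{proof}

\begin{remark}
Our results do not determine every possible value of the cellularity. Each infinite $\nu\leq\cardc$ occurs by Motorov's theorem \cite{Motorov89}: take the $\omega$th power of the first countable space obtained from the Cantor set by adding isolated duplicates of $\nu$ of its points. Under GCH, this fact and Theorem~\ref{THMpath} cover all infinite cardinals except the successors of uncountable regular cardinals. The obstacle to covering those is that our bound on the weight increases with each application of Theorem~\ref{THMdivide}.
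\end{remark}

\begin{question}
Is every infinite cardinal the cellularity of a homogeneous compactum? In particular, assuming GCH, is there a homogeneous compactum with cellularity exactly $\omega_2$?
\end{question}

\end{document}
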